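\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,paralist}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Qb}{\bar Q}
\newcommand{\T}{\mathcal T}
\newcommand{\np}[1]{\|#1\|_{\perp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Contact Processes on Transitive Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every finite vertex-transitive expander, whatever its
degree and local geometry, the contact process has the same phase
transition as on the complete graph. On $n$ vertices there is a critical
window of width $n^{-1/2}$, in which the extinction time has order
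$\sqrt n$. At distance $\varepsilon\geq n^{-1/2}$ from the critical rate,
the mean extinction time has order
$\varepsilon^{-1}\log(1+\varepsilon^2n)$ below and is
$\varepsilon^{-1}e^{\Theta(\varepsilon^2n)}$ above. Inside the window, every
scaling limit of the number of infected vertices is a logistic Feller
diffusion. The only hypotheses are transitivity and a spectral gap, which
may be an arbitrarily small constant.
\end{abstract}

\section{Introduction}

Let $V$ be a set of $n$ sites and $Q$ a symmetric stochastic matrix on $V$
with zero diagonal. The contact process, or SIS epidemic, with infection
rate $\lambda>0$ is the Markov chain on subsets of $V$ in which each
infected site $x$ recovers at rate $1$ and infects each site $y$ at rate
$\lambda Q(x,y)$. The main example is the transition matrix of simple random
walk on a $d$-regular graph; the rate per edge is then $\lambda/d$. We write
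$\xi^A_t$ for the process started from $A$, and $\T$ for the extinction time
of $\xi^V_t$. See \cite{Liggett} for background.

On the complete graph $|\xi_t|$ is a birth and death chain, and its phase
transition is known in detail \cite{BHL,Foxall}. In particular,
Dolgoarshinnykh and Lalley \cite{DL} showed that for
$\lambda=1+\mu/\sqrt n$ the process $|\xi_{t\sqrt n}|/\sqrt n$ converges to
the \emph{logistic Feller diffusion}
\begin{equation}\label{sde}
 dX_t=(\mu X_t-X_t^2)\,dt+\sqrt{2X_t}\,dB_t .
\end{equation}
This diffusion can be started from $+\infty$, and it is absorbed at $0$ in
finite time \cite{Lambert}.

On a sparse graph $|\xi_t|$ is not Markovian, and neighboring sites are
strongly correlated. For random regular graphs, Mourrat and Valesin
\cite{MV} proved that $\T$ is logarithmic in $n$ for fixed $\lambda$ below
the critical value of the infinite tree, and exponential above it. In the
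second regime Lalley and Su \cite{LS} proved a cutoff for the spread of a
single infection and identified the limiting density. They single out three
features of these graphs: expansion, homogeneity, and the local tree
structure. Both papers depend on the last of these, and both keep $\lambda$
away from the critical value. This leaves the following questions.

\medskip
\begin{compactenum}
\item[(A)] How, and over what range of $\lambda$, does $\T$ pass from
logarithmic to exponential?
\item[(B)] What is the density of infection near the transition?
\item[(C)] Is there a scaling limit at the transition, and does it depend
on the local geometry?
\end{compactenum}

\medskip
On infinite graphs, mean-field critical exponents follow from the triangle
condition \cite{AN,BW}. For the contact process this condition has been
verified on regular trees \cite{Sch98}, and in situations with a small
parameter: highly nonamenable graphs \cite{Sch01}, and lattices of high
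dimension or long range \cite{Sakai}. Swart \cite{Swart} proved that the
critical process on a nonamenable group dies out. For Bernoulli percolation,
the critical window of a finite transitive graph has been determined when
the triangle diagram is small \cite{BCHSS}, and on expanders of large girth
\cite{Nachmias}. On infinite nonamenable transitive graphs, Hutchcroft
\cite{Hutchcroft} proposed studying the two-point function of percolation as
an operator on $\ell^2$, and his conjecture that it is bounded at
criticality was recently proved in \cite{OpenAI}. We adopt the operator
point of view, but use no results from these papers.

In this paper we answer (A)--(C) using only expansion and homogeneity. For
$\gamma\in(0,1]$, call $(V,Q)$ a \emph{transitive $\gamma$-expander} if $Q$
is invariant under a transitive group of permutations of $V$ and its second
largest eigenvalue is at most $1-\gamma$. The class includes complete graphs
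and all expanding Cayley graphs, for instance those of
$SL_3(\mathbb Z/p\mathbb Z)$ with the elementary generators, which are not
locally tree-like. It also includes populations divided into equal
households, or arranged on a torus of any dimension, in which a fixed
fraction of all contacts is made uniformly at random. Our main results are as
follows.

\begin{Theorem}\label{THM1}
For each $\gamma\in(0,1]$ there is $C<\infty$ such that every transitive
$\gamma$-expander with $n\geq C$ sites has a critical rate
$\lambda_c\in[1,2/\gamma]$ with the following properties. Let
$0<\lambda\leq2/\gamma$ and $\varepsilon=|\lambda-\lambda_c|+n^{-1/2}$. If
$\lambda\leq\lambda_c$, then
\begin{equation}\label{main.sub}
 \frac{1}{C\varepsilon}\log(1+\varepsilon^2n)\leq\E\T\leq
 \frac{C}{\varepsilon}\log(1+\varepsilon^2n).
\end{equation}
If $\lambda\geq\lambda_c$, then
\begin{equation}\label{main.super}
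 \frac{1}{C\varepsilon}\,e^{\varepsilon^2n/C}\leq\E\T\leq
 \frac{C}{\varepsilon}\,e^{C\varepsilon^2n},
\end{equation}
and for all $0\leq t\leq(C\varepsilon)^{-1}e^{\varepsilon^2n/C}$,
\begin{equation}\label{main.density}
 \frac1C\Big(\varepsilon+\frac1{1+t}\Big)\leq\frac{\E|\xi_t^V|}{n}\leq
 C\Big(\varepsilon+\frac1{1+t}\Big).
\end{equation}
\end{Theorem}

These bounds determine $\lambda_c$ up to $O(n^{-1/2})$. By duality, the
density in \eqref{main.density} is also the probability that a single
infection survives to time $t$.

\begin{Theorem}\label{THM2}
Every sequence of transitive $\gamma$-expanders with $n\to\infty$ has a
subsequence along which the following holds, for suitable constants
$\kappa_1,\kappa_2,\kappa_3>0$ and $w_0\in\mathbb R$. Let
$\mu\in\mathbb R$ and $\lambda=\lambda_c+(w_0+\kappa_3\mu)/\sqrt n$. Then
the finite-dimensional distributions of
\[
 \Big(\kappa_1\,|\xi^V_{\kappa_2t\sqrt n}|\big/\sqrt n\Big)_{t>0}
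\]
converge to those of the diffusion \eqref{sde} started from $+\infty$, and
$\T/(\kappa_2\sqrt n)$ converges in law to its absorption time.
\end{Theorem}

Thus the local geometry affects only the location of the window and three
scale factors. A subsequence is needed because these factors differ from one
family of graphs to another. The proof also covers initial sets of size
$O(\sqrt n)$. Transitivity is used throughout, so the theorems do not apply
to random regular graphs themselves.

Section 2 collects general estimates. Section 3 proves a spectral bound for
the two-point function on bounded time scales, and section 4 extends it to
times of order $\sqrt n$. Theorem \ref{THM1} is proved in section 5 and
Theorem \ref{THM2} in section 6.

\section{Preliminaries: Kernels and Martingales}

Unless stated otherwise, $1/2\leq\lambda\leq2/\gamma$. Put $\Qb=(I+Q)/2$. We
use the graphical representation with recovery marks of rate $1$ and arrows
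$x\to y$ of rate $2\lambda\Qb(x,y)$. The loops $x\to x$ have no effect on
the process and serve only to remove periodicity. Every arrow carries an
independent label, uniform on $[0,1]$. We have
$\xi^A_t=\bigcup_{x\in A}\xi^x_t$. By time reversal, the random relation
$\{(x,y):y\in\xi^x_t\}$ has the same law as its transpose; we call this
\emph{duality}. Fix $o\in V$, write $\xi_t=\xi^o_t$, and set
\begin{gather*}
 P_t(A,B)=\PP\{\xi^A_t\cap B\neq\emptyset\},\qquad H_t(A)=\E|\xi^A_t|,\\
 m_t=\E|\xi_t|,\qquad M_t=\max_{s\leq t}m_s,\qquad
 \theta_t=\PP\{\xi_t\neq\emptyset\}=H_t(V)/n .
\end{gather*}
We regard $P_t=(P_t(x,y))$ as a symmetric matrix. Inequalities between
matrices are entrywise. The Markov property and duality give
\begin{equation}\label{basic}
 e^{-s}P_t\leq P_{s+t}\leq P_sP_t,\qquad m_{s+t}\leq m_sm_t,\qquad
 \theta_{s+t}\leq m_s\theta_t,\qquad P_t(x,y)\leq\theta_{t/2}^2 .
\end{equation}
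We also need a special case of the BK inequality:
\begin{equation}\label{BK}
 \PP\{v\in\xi^z_t,\ x\in\xi^A_t\setminus\xi^z_t\}\leq P_t(z,v)P_t(A,x).
\end{equation}
To see it, resample the recovery marks and outgoing arrows of each site
during the times when it belongs to $\xi^z$. The result is a graphical
representation independent of $\xi^z$, and every open path avoiding $\xi^z$
remains open in it.

A \emph{kernel} is a nonnegative matrix invariant under the transitive
group. All row and column sums of a kernel $K$ are equal, and we denote them
by $|K|$. Let $\np K\leq|K|$ be the $\ell^2$ operator norm of $K$ on
functions of mean zero. Thus
\[
 \np\Qb\leq\rho:=1-\gamma/2 .
\]
Let $\tr K=K(o,o)$ be the normalized trace, and $\|K\|_2$ the $\ell^2$ norm
of a row. The norm $\np\cdot$ is not monotone, so we write
\[
 K\preceq(a,b)\quad\text{if $K\leq K'$ for some kernel $K'$ with
 $\np{K'}\leq a$ and $|K'|\leq b$.}
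\]
Such bounds add under sums and multiply under products. They imply
\begin{equation}\label{mixing}
 K(x,y)\leq a+b/n,\qquad
 \langle\one_A,K\one_A\rangle\leq a|A|+b|A|^2/n .
\end{equation}
Collisions are measured by the symmetric kernel
\[
 \Gamma_t(x,y)=\E|\xi^x_t\cap\xi^y_t|=\sum_z\PP\{x,y\in\xi^z_t\}.
\]
It satisfies $|\Gamma_t|=\E|\xi_t|^2$, and
$\E\langle\one_{\xi_t},K\one_{\xi_t}\rangle=\tr(\Gamma_tK)$ for every kernel
$K$.

The next two lemmas are versions of standard tree-graph and covariance
estimates; compare \cite{AN,Swart}.

\begin{Lemma}\label{L.cov}
For all $A,A'\subset V$ and $z,z'\in V$,
\[
 0\leq\Cov\big(\one_{\{z\in\xi^A_t\}},\one_{\{z'\in\xi^{A'}_t\}}\big)
 \leq\int_0^t\sum_{x,v}\PP\{x\in\xi^A_s\cap\xi^{A'}_s\}
 (I+\lambda Q)(x,v)P_{t-s}(v,z)P_{t-s}(v,z')\,ds .
\]
In particular,
\begin{equation}\label{tree}
 \Gamma_t\leq P_t^2+(1+\lambda)M_t\int_0^tP_r^2\,dr .
\end{equation}
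\end{Lemma}

\begin{proof}
The martingales $P_{t-s}(\xi^A_s,z)$ and $P_{t-s}(\xi^{A'}_s,z')$ have
finite variation, so the covariance is the expected sum of the products of
their simultaneous jumps. Such a jump is caused by a recovery at $x$ or an
arrow $x\to v$, where $x$ is infected in both processes. The two jumps have
the same sign. Their sizes are bounded using
$0\leq P_r(B\cup\{v\},z)-P_r(B,z)\leq P_r(v,z)$, with $v=x$ for a recovery.
For \eqref{tree}, take $A=A'=\{y\}$ and sum over $y$.
\end{proof}

\begin{Lemma}\label{L.mart}
The martingale $Y_s=H_{t-s}(\xi^A_s)$, $0\leq s\leq t$, has jumps of size at
most $M_t$, and $d\langle Y\rangle_s\leq(1+\lambda)M_tY_s\,ds$. Moreover,
with constants depending only on $\gamma$,
\begin{compactenum}
\item[(a)] $\Var|\xi^A_t|\leq CtM_tH_t(A)$;
\item[(b)] $\PP\{|\xi^A_t|\leq H_t(A)/2\}\leq
\exp\big(-cH_t(A)/((1+t)M_t)\big)$;
\item[(c)] $0\leq\partial_\lambda H_t(A)\leq tH_t(A)$ and
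$0\leq\partial_\lambda\theta_t\leq2t\theta_t$.
\end{compactenum}
\end{Lemma}

\begin{proof}
Write the generator as $\mathcal U-\mathcal D$, where
\[
 \mathcal Uf(B)=\lambda\sum_{x\in B}\sum_yQ(x,y)[f(B\cup\{y\})-f(B)],\qquad
 \mathcal Df(B)=\sum_{x\in B}[f(B)-f(B\setminus\{x\})].
\]
Since $\mathcal DH_r(B)$ is the expected number of sites that lie in
$\xi^x_r$ for exactly one $x\in B$, we have $\mathcal DH_r\leq H_r$. Also
$(\mathcal U-\mathcal D)H_r=\partial_rH_r\leq(\lambda-1)H_r$, so
$\mathcal UH_r\leq\lambda H_r$. Adding one site changes $H_r$ by at most
$m_r$. This proves the first assertion and (a).

Let $\sigma=(1+\lambda)M_t$ and $1/v(s)=2\sigma(1+t)+\sigma(t-s)$, so that
$v'=\sigma v^2$ and $vM_t\leq1$. Since $e^{-x}\leq1-x+x^2$ for $|x|\leq1$,
the process $e^{-v(s)Y_s}$ is a supermartingale. As
$v(0)\geq\frac23v(t)$, Markov's inequality bounds the probability in (b) by
$e^{-v(t)Y_0/6}$.

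Duhamel's formula gives
$\partial_\lambda H_t(A)=\lambda^{-1}\E\int_0^t\mathcal UH_{t-s}(\xi_s^A)\,ds
\leq tH_t(A)$. For $\theta_t$ use $f_r=P_r(\cdot,V)$ in place of $H_r$. This
function decreases in $r$, so $\mathcal Uf_r\leq\mathcal Df_r\leq f_r$.
\end{proof}

\section{A Spectral Bound on Bounded Time Scales}

\subsection{Heuristics and Strategy}

From now on we fix a sequence of transitive $\gamma$-expanders with
$n\to\infty$, and pass to subsequences freely. Constants $c,C$ may depend on
the subsequence, and estimates are asserted for large $n$. This is enough
for Theorem \ref{THM1}: if it failed, there would be a sequence whose $k$th
member violates it with $C=k$, and no subsequence of it would admit a fixed
constant.

The functions $m_t(\lambda)$ and $\theta_t(\lambda)$ are Lipschitz on
compact sets, uniformly in $n$. We may therefore assume that they converge
locally uniformly, to limits $\bar m_t(\lambda)$ and
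$\bar\theta_t(\lambda)$. By submultiplicativity the growth rate
\[
 r(\lambda)=\lim_{t\to\infty}t^{-1}\log\bar m_t(\lambda)
 =\inf_{t>0}t^{-1}\log\bar m_t(\lambda)
\]
exists, and by Lemma \ref{L.mart}(c) it is continuous. Clearly
$r(\lambda)\leq\lambda-1$. The spectral gap gives
$\langle\one_A,Q\one_{A^c}\rangle\geq\gamma|A|(1-|A|/n)$, hence
$m_t'\geq(\lambda\gamma-1)m_t-\lambda\gamma\E|\xi_t|^2/n$ and
$r(\lambda)\geq\lambda\gamma-1$. So $r$ has a zero
$\lambda_*\in[1,1/\gamma]$. The goal of this section is the following.

\begin{Proposition}\label{P.short}
There are $\beta>0$ and $\varepsilon_0\in(0,1)$ such that, for all large $n$,
\[
 P_t\preceq(Ce^{-\beta t},Ce^{Ct})\qquad
 \text{for all $t\geq0$ and $\lambda\leq\lambda_*+\varepsilon_0$.}
\]
\end{Proposition}

In the rest of this section $\lambda=\lambda_*$, so that
$1\leq\bar m_t\leq e^{o(t)}$. Put $\bar M_t=\max_{s\leq t}\bar m_s$ and
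$\tau_t=1+\int_0^t\bar\theta_s\,ds$. By \eqref{basic}, it is enough to find
one time scale on which an average of the $P_t$ has small norm
$\np\cdot$. We shall see that an infection surviving to time $t$ can be
restarted from a single site about $\tau_t$ times, and that each restart
involves one step of $\Qb$. This bounds the norm by roughly
$\bar M_t/\tau_t$. The same restarts separate infected sites from one another
at little cost, and a second moment argument then gives
$\bar M_t\leq C\tau_t^{1/4}$. It remains to know that $\tau_t$ is unbounded.

\begin{Lemma}\label{L.tau}
$\tau_t\to\infty$ as $t\to\infty$.
\end{Lemma}

\begin{proof}
By Cauchy--Schwarz and Lemma \ref{L.mart}(a),
$\bar\theta_t\geq c\bar m_t/((1+t)\bar M_t)$. If $\bar M_t$ is bounded, then
$\bar m_t/\bar M_t$ is bounded below. Otherwise this ratio equals $1$ at
arbitrarily large times. In both cases $t\bar\theta_t\not\to0$, so the
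monotone function $\bar\theta$ is not integrable.
\end{proof}

\subsection{Restarting the Infection}

Call an arrow at time $r$ \emph{selected} if its tail lies in $\xi_{r-}$ and
its label is at most $1/(2\lambda|\xi_{r-}|)$. Selected arrows occur at rate
$1$ as long as $\xi$ is alive. Wait for the first one, and follow the contact
process started at that moment from its head, in the same graphical
representation. We call this process a \emph{branch}; it is contained in
$\xi$. When the branch dies, wait for the next selected arrow, and repeat.

Let $\Lambda_r(o,z)\,dr$ be the expected number of branches started at $z$
during $dr$. The kernel $\Lambda_r$ is the product of a kernel with $\Qb$.
Its row sum $\alpha_r$ is the probability that at time $r$ the process $\xi$
is alive but no branch is. At most one branch is alive at any time, so the
strong Markov property gives
\begin{equation}\label{restart}
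 P_t\geq\int_0^t\Lambda_rP_{t-r}\,dr,\qquad
 \theta_t=\alpha_t+\int_0^t\alpha_r\theta_{t-r}\,dr,\qquad
 \np{\Lambda_r}\leq\rho\alpha_r .
\end{equation}
For $L\geq1$ write $\hat f=\int_0^\infty e^{-t/L}f_t\,dt$. The identity in
\eqref{restart} says that $\hat\alpha=\hat\theta/(1+\hat\theta)$; in
particular $\int_0^\infty\alpha_r\,dr\leq1$. The first inequality says that
$\hat P-\hat\Lambda\hat P$ is nonnegative. It is therefore a kernel, with row
sum $(1-\hat\alpha)\hat m$. Hence
$\np{\hat P}\leq\rho\np{\hat P}+(1-\hat\alpha)\hat m$, that is,
\begin{equation}\label{infrared}
 \np{\hat P}\leq\frac{\hat m}{(1-\rho)(1+\hat\theta)} .
\end{equation}

\begin{Lemma}\label{L.sep}
For each $\delta>0$ there is $C_\delta$ with the following property. For
every $N\geq2$ there is $0<\ell\leq C_\delta\log N$ such that, for all large
$n$, some kernel $K\leq P_\ell$ satisfies
\[
 C_\delta^{-1}N^{-\delta}\leq|K|\leq1,\qquad\np K\leq1/N .
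\]
\end{Lemma}

\begin{proof}
We have $\int_0^S\alpha_r\,dr\geq\hat\alpha-e^{-S/L}$. By Lemma \ref{L.tau}
we can choose $L$, and then $S$, so that this is at least $\rho^\delta$ for
large $n$. Let $k=\lceil\log N/\log(1/\rho)\rceil$ and $\ell=kS$, and put
\[
 K=\int_0^\ell\Lambda^{*k}_r\,\frac{P_{\ell-r}}{2m_{\ell-r}}\,dr,
\]
where $*$ is convolution in time. For large $n$ we have $m_s\geq1/2$ on
$[0,\ell]$, so iterating \eqref{restart} gives $K\leq P_\ell$. Also
$\frac12\rho^{\delta k}\leq|K|\leq1$ and $\np K\leq\rho^k$.
\end{proof}

\subsection{A Second Moment Argument}

\begin{Lemma}\label{L.glue}
Let $K\leq P_\ell$ be a kernel, and let $A$ be a random set independent of
the graphical representation. With $D_\ell=C(1+\ell)^2M_\ell^4$,
\[
 \E|\xi^A_{\ell+t}|\geq
 \frac{(|K|\,m_t\,\E|A|)^2}
 {\E\langle\one_A,K\Gamma_tK^{\mathsf T}\one_A\rangle+D_\ell\,m_t\,\E|A|}.
\]
\end{Lemma}

\begin{proof}
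Let $Y(v)=\sum_{x\in A}\one_{\{v\in\xi^x_\ell\}}K(x,v)/P_\ell(x,v)$. Let
$Z(y)$ be the sum of $Y(v)$ over those $v$ for which there is an open path
from $(v,\ell)$ to $(y,\ell+t)$. Then $Z$ is supported in $\xi^A_{\ell+t}$,
and
\[
 \E\sum_yZ(y)=|K|\,m_t\,\E|A|,\qquad
 \E\sum_yZ(y)^2=\E\langle Y,\Gamma_tY\rangle .
\]
Given $A$, the mean of $Y$ is $K^{\mathsf T}\one_A$. The weights
$K/P_\ell$ are at most $1$, the entries of $\Gamma_t$ are at most $m_t$, and
the covariances in Lemma \ref{L.cov} are nonnegative. So the covariance of
$Y$ contributes at most $m_t|A|\sum_x\Cov(|\xi^o_\ell|,|\xi^x_\ell|)$ to the
second moment. By Lemmas \ref{L.cov} and \ref{L.mart}(a), the last sum is at
most $CM_\ell^2\int_0^\ell|\Gamma_s|\,ds\leq D_\ell$. Now apply
Cauchy--Schwarz.
\end{proof}

\begin{Proposition}\label{P.M}
$\bar M_t\leq C\tau_t^{1/4}$ for all $t\geq0$.
\end{Proposition}

\begin{proof}
We apply Lemma \ref{L.glue} twice, with $K$ from Lemma \ref{L.sep}. Since
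$\bar M_\ell=e^{o(\ell)}$ and $\ell\leq C_\delta\log N$, we have
$\lim_nD_\ell\leq C'_\delta N^\delta$.

(A) Take $\delta=1/6$ and $N=2(1+t)\bar M_t$, so that
$|\Gamma_t|\leq CN^2$. For deterministic $A$, \eqref{mixing} gives
$\langle\one_A,K\Gamma_tK^{\mathsf T}\one_A\rangle\leq C|A|+CN^2|A|^2/n$.
Hence, for fixed $t$,
\[
 H_{\ell+t}(A)\geq b|A|-O(|A|^2/n),\qquad b=cN^{-1/2}\bar m_t .
\]
Apply this at times $0,\ell+t,2(\ell+t),\dots$ and let $n\to\infty$. We get
$\bar m_{k(\ell+t)}\geq b^k$ for all $k$, so $b\leq1$. Thus
$\bar m_t\leq C\sqrt{(1+t)\bar M_t}$ for all $t$, and therefore
$\bar M_t\leq C(1+t)$.

(B) By \eqref{basic}, $\|P_r\|_2\leq m_r^{1/2}\theta_{r/2}$. Also
$\|P_r^2\|_2\leq m_r\|P_r\|_2$. So \eqref{tree} gives
$\limsup_n\|\Gamma_s\|_2\leq C\bar M_t^{5/2}\tau_t$ for $s\leq t$. Take
$\delta=1/24$ and $N=2\bar M_t^3\tau_t$, and let $A$ have the law of
$\xi_s$. Separating the constant functions from their orthogonal complement,
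\[
 \E\langle\one_A,K\Gamma_sK^{\mathsf T}\one_A\rangle
 =\tr(\Gamma_sK\Gamma_sK^{\mathsf T})
 \leq\np K^2\|\Gamma_s\|_2^2+|\Gamma_s|^2/n\leq C .
\]
Lemma \ref{L.glue} now gives $\bar m_{2s+\ell}\geq cN^{-1/8}\bar m_s^2$ for
all $s\leq t$. By (A), $\ell\leq t$ when $t$ is large, and then
$\bar M_{3t}\geq c\bar M_t^{3/2}\tau_t^{-1/8}$. Since
$\tau_{3t}\leq3\tau_t$, the ratio $f_t=\bar M_t/\tau_t^{1/4}$ satisfies
$f_{3t}\geq cf_t^{3/2}$ for large $t$. If $c^2f_t\geq2$ at one such $t$, then
$c^2f_{3^kt}\geq2^{(3/2)^k}$ for all $k$, contradicting (A). So $f$ is
bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P.short}]
Fix $L$ for the moment, and choose $t_0$ with $\bar m_{t_0}<2^{t_0/L}$. By
continuity in $\lambda$ and submultiplicativity, if $\varepsilon_0$ is small
and $n$ is large then
\begin{equation}\label{slow}
 m_t(\lambda_*+\varepsilon_0)\leq C_L2^{t/L}\qquad\text{for all }t.
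\end{equation}
So dominated convergence applies to $\hat m$. Proposition \ref{P.M} and the
inequality $\tau_t\leq(1+t/L)\tau_L$ give
$\lim_n\hat m\leq CL\tau_L^{1/4}$, while
$\lim_n(1+\hat\theta)\geq\tau_L/e$. By \eqref{infrared} and Lemma
\ref{L.tau}, we can fix $L$ so that $eL^{-1}\np{\hat P}\leq1/8$ for large
$n$.

Let $P'_t$ denote the kernel at rate $\lambda_*+\varepsilon_0$. Then
\[
 \frac1L\int_0^LP'_s\,ds\leq\frac eL\hat P+\frac1L\int_0^L(P'_s-P_s)\,ds .
\]
By Lemma \ref{L.mart}(c), the last kernel has row sum at most $1/8$ if
$\varepsilon_0$ is small. So the left side is $\preceq(1/4,C)$. Using
$P'_t\leq L^{-1}\int_0^LP'_sP'_{t-s}\,ds$ repeatedly, and then
$P'_r\leq e\int_r^{r+1}P'_s\,ds$, we obtain
\[
 P'_t\leq\Big(\frac1L\int_0^LP'_s\,ds\Big)^{\lfloor t/L\rfloor}
 e\int_0^{t+1}P'_s\,ds .
\]
By \eqref{slow} this is $\preceq(C2^{-t/L},Ce^{Ct})$. Smaller rates follow by
monotonicity.
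\end{proof}

\section{A Renewal Equation}

Proposition \ref{P.short} does not show that the infection equidistributes,
because the dominating kernel has exponentially large mass. To remove this
loss we restart many branches at once, at a small rate $q$. This gives a
renewal equation whose error is $q^2$ times a triangle diagram. The
computation is akin to the arguments of \cite{AN,BW} and to the first step
of a lace expansion, but here the small parameter is ours to choose.

\subsection{Launching Branches}

Fix $q\in(0,1)$, $R>0$ and $A\subset V$. Call a site of $\xi^A_r$ \emph{red}
if it belongs to a branch that has already been launched, and \emph{blue}
otherwise. Every arrow at a time $r\leq R$ with a blue tail and a label at
most $q$ \emph{launches} a new branch from its head. From now on
\[
 \Lambda_r(A,z)=2\lambda q\sum_x\PP\{x\text{ is blue at time }r\}\Qb(x,z),
 \qquad 0\leq r\leq R,
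\]
denotes the intensity of these launches. For singletons $A$ it is a kernel,
with row sum $\alpha_r$, and $\np{\Lambda_r}\leq\rho\alpha_r$. For
$B\subset V$ put $\Gamma^B_t(z,v)=\PP\{z,v\in\xi^B_t\}$, so that
$\sum_y\Gamma_t^{\{y\}}=\Gamma_t$.

\begin{Lemma}\label{L.renewal}
Suppose that $J^{-1}\leq m_s\leq J$ for $s\leq R$. For $t\geq R$,
\[
 P_t(A,B)=\int_0^R\sum_z\Lambda_r(A,z)P_{t-r}(z,B)\,dr
 +e^+_t(A,B)-e^-_t(A,B),
\]
where
\begin{align*}
 0\leq e^-_t(A,B)&\leq Cq^2\iint_{s,r\geq0,\ s+r\leq R}
 \E\big\langle\one_{\xi^A_s},
 P_r\Qb\,\Gamma^B_{t-s-r}P_r\Qb\,\one_{\xi^A_s}\big\rangle\,ds\,dr,\\
 0\leq e^+_t(A,B)&\leq\Big(J|A|e^{-qR/J^2}+\sum_ye^-_R(A,y)\Big)
 \max_xP_{t-R}(x,B).
\end{align*}
\end{Lemma}

\begin{proof}
Let $N$ be the number of branches meeting $B$ at time $t$. The integral
equals $\E N$, so the identity holds with
\[
 e^-_t=\E(N-1)^+,\qquad e^+_t=\PP\{\xi^A_t\cap B\neq\emptyset,\ N=0\}.
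\]
A launch contributes to $(N-1)^+$ exactly when both its head and some site
that was already red are connected to $B$. By duality,
\[
 e^-_t\leq2\lambda q\int_0^R\sum_{x,v}
 \PP\{x\text{ blue},\ v\text{ red at time }r\}\,(\Qb\Gamma^B_{t-r})(x,v)\,dr .
\]
On the event in the integrand, some branch launched at a time $s<r$
contains $v$ but not $x$. Applying \eqref{BK} at time $s$ bounds its
probability by
\[
 2\lambda q\int_0^r\E\big[(P_{r-s}\one_{\xi^A_s})(x)\,
 (P_{r-s}\Qb\one_{\xi^A_s})(v)\big]\,ds .
\]
This proves the bound on $e^-_t$.

Let $b_s$ be the expected number of blue sites at time $s$. Clearly
$e^+_t\leq b_R\max_xP_{t-R}(x,B)$. Let $f_s$ be the expected number of sites
of $\xi^A_R$ that lie in no branch launched before time $s$. Then
$f_0\leq J|A|$, $f_R=b_R$ and $f_s\leq Jb_s$. Moreover
$f_s'=-2\lambda q\,b_sm_{R-s}+g_s$. Here $g_s\geq0$ accounts for the overlap
at time $R$ of a branch launched at time $s$ with earlier branches, so
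$\int_0^Rg_s\,ds=\sum_ye^-_R(A,y)$. Hence $f'_s\leq-qJ^{-2}f_s+g_s$, and
integration completes the proof.
\end{proof}

\subsection{Equidistribution}

Call a pair $(\lambda,T)$ \emph{$J$-regular} if
$1/2\leq\lambda\leq\lambda_*+\varepsilon_0$, $T\leq\sqrt n$, and
$J^{-1}\leq m_t(\lambda)\leq J$ for all $t\leq T$.

\begin{Proposition}\label{P.long}
If $(\lambda,T)$ is $J$-regular and $p\geq2$, then for all $t\leq T$,
\[
 P_t\preceq(C(1+t)^{-p},C),\qquad\Gamma_t\preceq(C,C(1+t)),
\]
where $C$ depends on $J$ and $p$.
\end{Proposition}

\begin{proof}
Let $t_0$ be a small multiple of $\log n$. Use Proposition \ref{P.short} and
\eqref{mixing} for $t\leq t_0$, and $P_t\leq P_{t_0}P_{t-t_0}$ for $t>t_0$.
This gives $c_0>0$ such that
\begin{equation}\label{entries}
 P_t(x,y)\leq C(e^{-\beta t}+n^{-c_0})\qquad(t\leq T).
\end{equation}
Let $S\leq\min(T,n^{c_0/3})$. An entry of a product of kernels is at most the
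largest entry of any one factor times the row sums of the others. Expand
$\Gamma_s$ and $\Gamma_{s'}$ by \eqref{tree}, and apply \eqref{entries} to
the factor with the longest time. For $s,s'\leq S$ we obtain
\[
 \int_0^S\tr(\Gamma_sP_r\Qb\,\Gamma_{s'}P_r\Qb)\,dr
 \leq C(1+S^3n^{-c_0})\leq C .
\]
Suppose that $S$ is large, and apply Lemma \ref{L.renewal} to singletons with
$q=S^{-1/2}$ and $R=q^{-1}\log^2S$. For $R\leq t\leq S$, the kernels
$e^\pm_t$ have row sums at most $C(q^2R+e^{-qR/J^2})\leq CS^{-1/4}$.
Therefore
\[
 \int_0^R\alpha_rm_{t-r}\,dr\leq m_t+CS^{-1/4},\qquad
 \np{P_t}\leq\rho\int_0^R\alpha_r\np{P_{t-r}}\,dr+CS^{-1/4}.
\]
So $a_t=\np{P_t}/m_t\leq1$ satisfies
$a_t\leq\rho\sup_{[t-R,t]}a+CS^{-1/4}$. By induction,
$\sup_{[kR,S]}a\leq\rho^k+CS^{-1/4}$. Taking $k=\lfloor S/R\rfloor$ gives
$\np{P_S}\leq CS^{-1/4}$.

For large $t\leq T\leq\sqrt n$ we may take $S=t^{c_1}$, where
$c_1=\min(1/2,2c_0/3)$. The first claim then follows from
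$P_t\leq P_S^kP_{t-kS}$ with the fixed exponent $k=\lceil4p/c_1\rceil$. For
bounded $t$ it is trivial. The second claim follows from \eqref{tree}.
\end{proof}

\subsection{Growth of Sets and Dependence on the Infection Rate}

\begin{Lemma}\label{L.growth}
There is $c_2>0$, independent of $J$, and for each $J$ there is $\eta_J>0$,
such that if $(\lambda,t)$ is $J$-regular and $|A|\leq\eta_Jn/(1+t)$, then
\[
 H_t(A)\geq c_2\,m_t^2\,|A|/M_t .
\]
\end{Lemma}

\begin{proof}
Cauchy--Schwarz, applied to the counts $|\{x\in A:y\in\xi^x_t\}|$, gives
$H_t(A)\geq(m_t|A|)^2/\langle\one_A,\Gamma_t\one_A\rangle$. Put
$f(r)=\langle\one_A,P_r^2\one_A\rangle/|A|$. By \eqref{tree}, it suffices to
bound $f(t)+\int_0^tf$ independently of $J$. For $r\leq r_0$, Proposition
\ref{P.short} gives $f(r)\leq Ce^{-2\beta r}+Ce^{Cr_0}|A|/n$, with $C$
independent of $J$. For $r_0<r\leq t$, Proposition \ref{P.long} gives
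$f(r)\leq C_J((1+r)^{-4}+|A|/n)$. Choose $r_0$ large in terms of $J$, and
then $\eta_J$ small.
\end{proof}

\begin{Lemma}\label{L.slope}
If $(\lambda,T)$ is $J$-regular and $T\geq1$, then
$\partial_\lambda m_T\geq c_JT$.
\end{Lemma}

\begin{proof}
Put $F=(I+Q)e^{\lambda Q}$ and $Z(A,B)=\langle\one_A,F\one_B\rangle$. We first
show that
\begin{equation}\label{pivotal}
 \partial_\lambda P_1(A,B)\geq c_k\langle\one_A,Q\one_B\rangle
 \qquad\text{whenever }Z(A,B)\leq k .
\end{equation}
Fix distinct $x\in A$ and $v\in B$, and consider the following two events in
the time interval $[0,1]$.
\begin{compactenum}
\item[(1)] The first recovery at $x$ falls in $(2/3,1]$. The site $v$ has a
recovery in $[0,1/3]$ and none later. Every other site of $A\cap B$ has a
recovery.
\item[(2)] Let $\zeta$ be the process started from $A$ that ignores all
recoveries and all arrows into $B$. No arrow, other than a loop, leads from
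$\zeta$ into $B$.
\end{compactenum}
The events are independent. The first has probability at least $c^{k+2}$,
because $|A\cap B|\leq k$. Since
$\PP\{y\in\zeta_s\}\leq(e^{\lambda Q}\one_A)(y)$, Jensen's inequality shows
that the second has probability at least $e^{-\lambda k}$. When both occur,
$\xi^A_1\cap B=\emptyset$, but an extra arrow $x\to v$ at any time in
$(1/3,2/3)$ would put $v$ in $\xi^A_1$. Russo's formula for Poisson processes
gives \eqref{pivotal}.

For an integer $0\leq j\leq T-1$, let $B^y_j$ be the set of sites at time
$j+1$ that are connected to $(y,T)$. It is independent of $\xi_j$ and has
the law of $\xi^y_{T-j-1}$. Varying the rate separately in each interval
$[j,j+1]$ gives
\[
 \partial_\lambda m_T\geq\sum_j\sum_y\E\big[(\partial_\lambda P_1)(\xi_j,B^y_j)\big].
\]
By Lemma \ref{L.mart}(a), there is $C_1=C_1(J)$ such that
$\E[|\xi_j|;|\xi_j|\leq C_1\sqrt n]\geq1/(2J)$. For $|A|\leq C_1\sqrt n$,
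Proposition \ref{P.long} gives
\[
 \sum_y\E\langle\one_A,Q\one_{B^y_j}\rangle\geq|A|/J,\qquad
 \sum_y\E Z(A,B^y_j)^2=\langle\one_A,F\Gamma_{T-j-1}F\one_A\rangle\leq C_J|A| .
\]
Since $Q\leq F$, the terms with $Z>k$ contribute at most $C_J|A|/k$ to the
first sum. Take $k=2JC_J$. By \eqref{pivotal}, each $j$ then contributes at
least a positive constant to $\partial_\lambda m_T$.
\end{proof}

\section{Extinction Time and Infection Density}

Let $J_0=\max(2,2/c_2)$. Suppose that $\lambda\leq\lambda_*+\varepsilon_0$
and that $m_s(\lambda)$ first reaches $J_0$ at a time $t\leq\sqrt n$. Then
$m_s\geq m_t/m_{t-s}\geq1$ for $s\leq t$, so $(\lambda,t)$ is $J_0$-regular.
By Lemma \ref{L.growth},
\begin{equation}\label{double}
 H_t(A)\geq2|A|\qquad\text{whenever }|A|\leq\eta_{J_0}n/(1+t).
\end{equation}
We define $\lambda_c$ to be the least $\lambda$ for which
$M_{\sqrt n}(\lambda)=J_0$.

\begin{Proposition}\label{P.crit}
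We have $1\leq\lambda_c\leq\lambda_*+\varepsilon_0/2$. Moreover, there are
$c_3\in(0,1]$ and $C_3<\infty$ such that:
\begin{compactenum}
\item[(a)] $1\leq m_t(\lambda_c)\leq J_0$ for $t\leq c_3\sqrt n$;
\item[(b)] if $C_3/\sqrt n\leq\Delta\leq\varepsilon_0/2$, then
$m_t(\lambda_c-\Delta)\leq Ce^{-c\Delta t}$ for all $t$, and
$m_t(\lambda_c+\Delta)$ reaches $J_0$ by time $\min(C/\Delta,\sqrt n)$;
\item[(c)] $\theta_t(\lambda_c)\leq C/(1+t)$ for $t\leq\sqrt n$.
\end{compactenum}
\end{Proposition}

\begin{proof}
Since $m_t\leq e^{(\lambda-1)t}$, we have $\lambda_c\geq1$. By Lemma
\ref{L.slope} there is $C_2\geq1$ with the following property:
\begin{equation}\label{interval}
 \text{no interval of rates of length $\Delta\leq1$ has
 $(\lambda,C_2/\Delta)$ $J_0$-regular throughout.}
\end{equation}
For large $n$ we have $m_t(\lambda_*)\geq1/2$ for
$t\leq2C_2/\varepsilon_0$. So \eqref{interval} forces
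$M_{\sqrt n}(\lambda_*+\varepsilon_0/2)>J_0$. Hence $\lambda_c$ exists and
satisfies the stated upper bound.

(a) Let $t\leq\sqrt n$ be the first time at which $m_t(\lambda_c)=J_0$. We
have seen that $m_s\geq1$ on $[0,t]$. If $2t\leq\sqrt n$, then
\eqref{double} and Lemma \ref{L.mart}(a) give
\[
 J_0\geq m_{2t}\geq2\,\E\big[|\xi_t|;\ |\xi_t|\leq\eta_{J_0}n/(1+t)\big]
 \geq2J_0-C(1+t)^2/n .
\]
In any case, then, $t\geq c_3\sqrt n$.

(b) Let $C_3=C_2/c_3$ and $T=C_2/\Delta\leq c_3\sqrt n$. By (a),
monotonicity and \eqref{interval}, there is $t_1\leq T$ with
$m_{t_1}(\lambda_c-\Delta)\leq1/2$. Hence
$m_t(\lambda_c-\Delta)\leq J_02^{-\lfloor t/t_1\rfloor}$. For the same
reason $M_T(\lambda_c+\Delta)>J_0$.

(c) We use a relative entropy comparison, as Dewan and Muirhead \cite{DM}
did for percolation. The relative entropy $\mathcal H$ of the law of the
process on $[0,t]$ at rate $\lambda'$, with respect to its law at rate
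$\lambda$, satisfies
\begin{equation}\label{entropy}
 \mathcal H\leq\Big(\lambda'\log\frac{\lambda'}{\lambda}-\lambda'+\lambda\Big)
 \E_{\lambda'}\!\int_0^t|\xi^A_s|\,ds
 \leq C(\lambda-\lambda')^2\,\E_{\lambda'}\!\int_0^t|\xi^A_s|\,ds .
\end{equation}
Relative entropy dominates squared Hellinger distance, so
$\PP_{\lambda'}(E)\leq2\PP_\lambda(E)+2\mathcal H$ for every event $E$. Take
$\lambda'=\lambda_c$ and $\lambda=\lambda_c-C_4/t$. By (b), we can choose
$C_4\geq C_3$ so that $m_{t/2}(\lambda)\leq1/16$ for all large
$t\leq\sqrt n$. Then \eqref{basic} gives
\[
 \theta_t(\lambda_c)\leq2\theta_t(\lambda)+C/t
 \leq\tfrac18\theta_{t/2}(\lambda_c)+C/t,
\]
and iteration shows that $t\theta_t(\lambda_c)$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM1}]
Let $\Delta=|\lambda-\lambda_c|$. We may assume that
$\Delta\leq\varepsilon_0/2$. The other rates are covered by monotonicity and
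the trivial bounds $\log n\leq\E\T\leq e^{Cn}$ and $\theta_t\leq1$.

\emph{Upper bounds.} Apply Lemma \ref{L.mart}(c) and Proposition
\ref{P.crit}(c) at time $\min(t,1/\varepsilon)$. This gives
\begin{equation}\label{theta}
 \theta_t(\lambda)\leq C\big(\varepsilon+1/(1+t)\big)\qquad\text{for all }t,
\end{equation}
which is the upper bound in \eqref{main.density}.

Let $\lambda'=\lambda_c-\max(\Delta,C_3/\sqrt n)$. Run the process from $V$
at rate $\lambda$ for time $1/\varepsilon$, and then at rate $\lambda'$ for
time $t+1/\varepsilon$. It survives with probability at most
\[
 n\theta_{1/\varepsilon}(\lambda)\,m_t(\lambda')\,
 \theta_{1/\varepsilon}(\lambda')\leq C\varepsilon^2n\,e^{-c\varepsilon t}.
\]
This is at most $1/2$ for $t=C\varepsilon^{-1}\log(1+\varepsilon^2n)$. If
$\lambda'=\lambda$, the Markov property and monotonicity give the upper
bound in \eqref{main.sub}. In general, by \eqref{entropy}, the relative
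entropy of the modified process with respect to the true one is
\[
 \mathcal H\leq C\varepsilon^2\cdot\varepsilon n\int_0^\infty
 m_s(\lambda')\,ds\leq C\varepsilon^2n .
\]
So the true process dies within the same time with probability at least
$e^{-2(\mathcal H+\log2)}\geq e^{-C\varepsilon^2n}$. This proves the upper
bound in \eqref{main.super}. It also covers the remaining case of
\eqref{main.sub}, in which $\varepsilon^2n$ is bounded.

\emph{Lower bounds.} Let $T=c_3/\varepsilon$. By Proposition
\ref{P.crit}(a) and Lemma \ref{L.mart}(c), the pair $(\lambda,T)$ is
$J$-regular for a fixed $J$. By Lemmas \ref{L.growth} and \ref{L.mart}(b),
there is $c_4\in(0,1)$ such that for $t\leq T$ and $|A|\leq\eta_Jn/(1+t)$,
\begin{equation}\label{step}
 H_t(A)\geq2c_4|A|,\qquad
 \PP\{|\xi^A_t|\leq c_4|A|\}\leq e^{-c|A|/(1+t)} .
\end{equation}
Taking $A$ as large as allowed gives $\theta_t\geq c/(1+t)$ for $t\leq T$,
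and $\PP\{\T>T\}\geq c$. This proves all the lower bounds when
$\varepsilon^2n$ is bounded, so assume that $\varepsilon^2n$ is large.

Apply \eqref{step} over successive intervals of length $T$, to subsets of
size $\lceil c_4^k\,c\varepsilon n\rceil$ for $k=0,1,\dots$, as long as these
sizes exceed a large multiple of $1/\varepsilon$. There are at least
$c\log(\varepsilon^2n)$ such steps, and their failure probabilities sum to
at most $1/2$. This proves the lower bound in \eqref{main.sub}.

Finally let $\lambda>\lambda_c$, and let $t_1$ be the first time at which
$m_{t_1}=J_0$. By Proposition \ref{P.crit}(b),
$c\leq t_1\leq\min(C/\varepsilon,\sqrt n)$. Put
$a=\lfloor\eta_{J_0}n/(1+t_1)\rfloor\geq c\varepsilon n$. By \eqref{double}
and Lemma \ref{L.mart}(b), an infected set of size at least $a$ still has
size at least $a$ after time $t_1$, except with probability
$e^{-cn/t_1^2}$. So with probability at least $1/2$ we have
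$|\xi^V_t|\geq a$ at time $t=t_1\lfloor\frac12e^{cn/t_1^2}\rfloor$. This time
is at least $c\varepsilon^{-1}e^{c\varepsilon^2n}$, because
$x^{-1}e^{yx^2}\geq e^y$ for $x,y\geq1$. As $\theta_t$ is nonincreasing, the
lower bounds in \eqref{main.super} and \eqref{main.density} follow.
\end{proof}

\section{The Diffusion Limit}

Throughout this section $\lambda=\lambda_c+w/\sqrt n$ with $w$ bounded, so
$(\lambda,c_3\sqrt n)$ is $J$-regular for a fixed $J$. We show first that on
the intermediate time scale $u=n^{1/20}$ the process forgets everything about
its initial state except one number. We then show that self-duality leaves
only one possibility for the evolution of this number. The self-duality of
\eqref{sde} itself is known; see \cite{HW}.

\subsection{Loss of Memory}

By Proposition \ref{P.long} with $p=20$,
\begin{equation}\label{flat}
 P_t(x,y)\leq C/n\qquad(u/8\leq t\leq c_3\sqrt n).
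\end{equation}
In this subsection all times are $O(u)$ and all sets have size
$O(\sqrt n)$, and error terms are uniform over such times and sets. Let
$t\geq u/4$. Apply Lemma \ref{L.cov} to $\xi^B$, split the integral at
$t/2$, and use \eqref{flat} on the longer of the two time intervals. This
gives
\begin{equation}\label{covB}
 \Gamma^B_t(z,v)-P_t(z,B)P_t(v,B)\leq\frac{|B|}{n}K_t(z,v),\qquad
 K_t(z,v):=C\int_0^tP_r^2(z,v)\,dr+\frac{Ct}{n}.
\end{equation}
Note that $K_t\preceq(C,Cu)$. We launch branches with $q=u^{-1/2}$ and
$R=q^{-1}\log^2u$, and let $h(A)$ be the expected number of launches when the
initial set is $A$.

\begin{Lemma}\label{L.linear}
For $|A|\leq n^{1/3}$ and $t\geq u$,
\[
 P_t(A,B)=\frac{h(A)H_t(B)}{n}+o\Big(\frac{|A||B|}{n}\Big),\qquad
 H_t(A)=h(A)m_t+o(|A|).
\]
Moreover, $m_{ju}=m_u+o(1)$ for each fixed integer $j\geq1$.
\end{Lemma}

\begin{proof}
By \eqref{flat} and \eqref{covB}, for $t\geq u/4$ the matrix
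$(n/|B|)\Gamma^B_t$ is dominated by a kernel $K\preceq(C,C\sqrt n)$. Also
$\Gamma_t\preceq(C,C\sqrt n)$. For any such $K$ and $r,s\leq R$, we get from
\eqref{mixing} and Lemma \ref{L.mart}(a)
\[
 \E\langle\one_{\xi^A_s},P_r\Qb KP_r\Qb\one_{\xi^A_s}\rangle
 \leq C\big((1+r)^{-2}+n^{-1/6}\big)|A| .
\]
The integral of this over $r\leq R$ is at most $C|A|$. So Lemma
\ref{L.renewal} gives, for $t\geq u/2$,
\begin{equation}\label{renew}
 P_t(A,B)=\int_0^R\sum_z\Lambda_r(A,z)P_{t-r}(z,B)\,dr
 +O\big(q^{1/2}|A||B|/n\big).
\end{equation}

Summing over singletons gives
$m_t=\int_0^R\alpha_rm_{t-r}\,dr+O(q^{1/2})$. Let $a=\int_0^R\alpha_r\,dr$,
and iterate this equation $k_1=\lfloor q^{-1/4}\rfloor$ times starting from
$t=u$. This is allowed because $k_1R=o(u)$, and the accumulated error is
$o(1)\max(1,a^{k_1})$. Since $m_t$ is bounded above and below, so is
$a^{k_1}$. Hence $a^k\to1$ for $k=\lfloor q^{-1/8}\rfloor$.

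Now let $\varphi_t(z)=nP_t(z,B)/|B|$. This function is bounded, and its
average over $z$ is $\bar\varphi_t=H_t(B)/|B|$. Iterate \eqref{renew} $k$
times for singletons $A$. Since
$\int\np{\Lambda^{*k}_r}\,dr\leq(a\rho)^k=o(n^{-1/2})$, we obtain
\begin{equation}\label{smooth}
 \varphi_t(z)=\int\alpha^{*k}_r\,\bar\varphi_{t-r}\,dr+o(1)
 \qquad(t\geq3u/4).
\end{equation}
The integral does not depend on $z$. We claim that it changes by $o(1)$ when
$t$ is shifted by at most $R$. The expected number of red sites at time $r$
is at most $2\lambda qrJ^2$, so $\alpha_r\geq cq$ for $r\leq c/q$. Thus the
probability density $\alpha/a$ has a uniform component on $[0,c/q]$, of mass
bounded below. With probability $1-o(1)$, a sum of $k$ independent samples
from it contains at least $c'k$ such uniform summands. Their sum has a
unimodal density bounded by $Cq/\sqrt k$. A shift by at most $R$ changes this
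density in $L^1$ by at most $CqR/\sqrt k=o(1)$, which proves the claim.

By \eqref{smooth}, therefore, $P_{t-r}(z,B)=H_t(B)/n+o(|B|/n)$ for all $z$,
$r\leq R$ and $t\geq u$. Insert this in \eqref{renew}. Summing over
singletons $B$ gives $H_t(A)=h(A)(m_t+o(1))+o(|A|)$. In particular
$h(A)\leq C|A|$, and both formulas follow.

Finally, average the second formula over $A=\xi_u$. Sets larger than
$n^{1/3}$ contribute $O(un^{-1/3})$ by Lemma \ref{L.mart}(a). So
$m_{t+u}=gm_t+o(1)$, where $g$ does not depend on $t$. Since
$m_{ju}\in[1/J,J]$ for every fixed $j$, we must have $g\to1$.
\end{proof}

Define the \emph{weight} of a set by
\[
 W(A)=H_{3u}(A)/\sqrt{n\,m_u},
\]
evaluated at $\lambda_c$. By Lemma \ref{L.mart}(c), evaluating it at
$\lambda$ instead changes it by a factor $1+o(1)$. Adding a site increases
$W$ by at most $C/\sqrt n$. By Lemma \ref{L.growth},
$W(A)\geq c|A|/\sqrt n$ for $|A|\leq cn/u$.

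\begin{Proposition}\label{P.memory}
Uniformly over sets $A,B$ of size $O(\sqrt n)$,
\begin{equation}\label{exp}
 1-P_{3u}(A,B)=e^{-W(A)W(B)}+o(1).
\end{equation}
Moreover, both $W(\xi^A_{3u})$ and $|\xi^A_{3u}|/\sqrt{n\,m_u}$ equal
$W(A)+o(1)$ in probability.
\end{Proposition}

\begin{proof}
List $A$ as $x_1,x_2,\dots$, and partition $\xi^A_u$ into the families
$A_i=\xi^{x_i}_u\setminus\bigcup_{j<i}\xi^{x_j}_u$. By Lemma
\ref{L.mart}(a), all $|A_i|$ are at most $n^{1/3}$ with probability
$1-O(un^{-1/6})$. For a kernel $K\preceq(C,Cu)$, \eqref{BK} and Proposition
\ref{P.long} give
\begin{equation}\label{families}
 \E\sum_{i\neq j}\langle\one_{A_i},K\one_{A_j}\rangle
 \leq\langle\one_A,P_uKP_u\one_A\rangle\leq Cu=o(\sqrt n).
\end{equation}
Let $t$ be a fixed positive integer multiple of $u$. In probability, and up
to errors $o(\sqrt n)$,
\begin{equation}\label{chain}
 m_u\sum_ih(A_i)=\sum_iH_t(A_i)=H_t(\xi^A_u)=H_{u+t}(A).
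\end{equation}
The first equality is Lemma \ref{L.linear}. The second is
inclusion--exclusion together with \eqref{families} for $K=\Gamma_t$. The
third is Lemma \ref{L.mart}(a). The left side of \eqref{chain} does not
depend on $t$, so $H_{2u}(A)$, $H_{3u}(A)$ and $H_{6u}(A)$ agree up to
$o(\sqrt n)$. With Lemma \ref{L.mart}(a), this proves the last assertion.

Now condition on the graphical representation up to time $u$. Let $I_z$
indicate an open path from $(z,u)$ to $B\times\{3u\}$, and put
$I_S=\max_{z\in S}I_z$. Both $I_S$ and $\sum_{z\in S}I_z-I_S$ are increasing,
so Harris' inequality gives
\[
 0\leq\Cov(I_S,I_{S'})\leq\sum_{z\in S,\,v\in S'}\Cov(I_z,I_v);
\]
this device is due to Newman \cite{Newman}. Adding the families one at a time
and using \eqref{covB}, we get
\[
 \Big|1-P_{2u}(\xi^A_u,B)-\prod_i\big(1-P_{2u}(A_i,B)\big)\Big|
 \leq\frac{|B|}{n}\sum_{i\neq j}\langle\one_{A_i},K_{2u}\one_{A_j}\rangle .
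\]
The right side tends to $0$ in mean by \eqref{families}. By \eqref{flat},
$\max_iP_{2u}(A_i,B)\to0$ in probability. By Lemma \ref{L.linear} and
\eqref{chain}, $\sum_iP_{2u}(A_i,B)=W(A)W(B)+o(1)$ in probability. Taking
expectations gives \eqref{exp}.
\end{proof}

\subsection{Identification of the Limit}

\begin{Proposition}\label{P.limit}
Along a subsequence, there are constants $\sigma,\nu_1>0$ and
$\nu_0\in\mathbb R$ with the following property. For every $w\in\mathbb R$
and all sets $A_n$ with $W(A_n)\to a<\infty$, the finite-dimensional
distributions of $W(\xi^{A_n}_{t\sqrt n})$ converge to those of
\begin{equation}\label{sde2}
 dX_t=\big((\nu_0+\nu_1w)X_t-\sigma X_t^2\big)\,dt+\sqrt{2\sigma X_t}\,dB_t,
 \qquad X_0=a .
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1: a self-dual semigroup.} Fix $w$, and let $\mathbb D$ be the
nonnegative part of a countable $\mathbb Q$-linear subspace of $\mathbb R$
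containing $1$. Compute $P_{t\sqrt n+3u}(A,B)$ from \eqref{exp} and the
Markov property. Since this probability is symmetric in $A$ and $B$,
\begin{equation}\label{dual}
 \E e^{-W(\xi^A_{t\sqrt n})W(B)}=\E e^{-W(A)W(\xi^B_{t\sqrt n})}+o(1).
\end{equation}
For each rational $b\geq0$ choose sets $B$ with $W(B)\to b$. Pass to a
subsequence along which the laws of all the $W(\xi^B_{t\sqrt n})$,
$t\in\mathbb D$, converge. By \eqref{dual} and tightness, whenever
$W(A_n)\to a$ the law of $W(\xi^{A_n}_{t\sqrt n})$ converges to a limit
$\pi_t(a,\cdot)$. This limit depends only on $a$, is continuous in $a$, and
satisfies
\begin{equation}\label{selfdual}
 \int e^{-by}\pi_t(a,dy)=\int e^{-ay}\pi_t(b,dy)\qquad(a,b\geq0).
\end{equation}
The sets $A_n$ are arbitrary. So the Markov property shows that
$(\pi_t)_{t\in\mathbb D}$ is a semigroup, and that the finite-dimensional
distributions at times in $\mathbb D$ converge to those of the corresponding
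Markov process.

\emph{Step 2: the generator.} Let $\mathcal M_t(a)$ and $\mathcal V_t(a)$ be
the mean and variance of $\pi_t(a,\cdot)$, with $t$ small. The variable
$W(\xi^A_{t\sqrt n})$ is the terminal value of the martingale
\[
 Y_s=H_{3u+t\sqrt n-s}(\xi^A_s)/\sqrt{n\,m_u},\qquad0\leq s\leq t\sqrt n,
\]
up to a factor $1+o(1)$. Its jumps are $O(n^{-1/2})$, and
$d\langle Y\rangle_s\leq Cn^{-1/2}Y_s\,ds$. By Burkholder's inequality and
Lemma \ref{L.growth},
\begin{equation}\label{moments}
 \mathcal M_t(1)\geq c,\quad\mathcal M_t(a)\leq Ca,\quad
 \mathcal V_t(a)\leq Cat,\quad
 \int(y-\mathcal M_t(a))^4\pi_t(a,dy)\leq C(1+a)^2t^2,
\end{equation}
with $C$ independent of $a$. Expand the logarithm of each side of
\eqref{selfdual} about the mean. Locally uniformly in $a$ and $b$,
\[
 b\mathcal M_t(a)-\tfrac12b^2\mathcal V_t(a)
 =a\mathcal M_t(b)-\tfrac12a^2\mathcal V_t(b)+O(t^{3/2}).
\]
Take $b=1$ and $b=2$, and solve for $\mathcal M_t(a)$ and $\mathcal V_t(a)$.
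Up to $O(t^{3/2})$, each is a linear combination of $a$ and $a^2$.
Substituting back shows that the coefficients of $a^2b$ and $ab^2$ agree to
the same order. So there are numbers $g_t,v_t,z_t$ such that
\[
 \mathcal M_t(a)=g_ta-v_ta^2+O(t^{3/2}),\qquad
 \mathcal V_t(a)=2v_ta+z_ta^2+O(t^{3/2}).
\]
The bound $0\leq\mathcal V_t(a)\leq Cat$ for $a=1,2$ gives $v_t,z_t=O(t)$.
The same bound for arbitrarily large $a$ gives $z_t=o(t)$. Also $g_t$ is
bounded above and below by positive constants.

Next use $\mathcal M_{2t}(a)=\int\mathcal M_t(y)\,\pi_t(a,dy)$ for $a=1,2$.
By \eqref{moments}, values of $y$ beyond a large constant contribute
$O(t^2)$. Comparing coefficients,
\[
 g_{2t}=g_t^2+O(t^{3/2}),\qquad v_{2t}=(g_t+g_t^2)v_t+O(t^{3/2}).
\]
Thus $t^{-1}\log g_t$ changes by $O(t^{1/2})$ when $t$ is doubled. It is
therefore bounded for small $t\in\mathbb D$, and it converges along
$t=2^{-k}$ to a limit $\nu$. It follows in the same way that $v_t/t$
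converges along $t=2^{-k}$, to a limit $\sigma\geq0$.

So for $t=2^{-k}$, and locally uniformly in $a$, the increment of the Markov
chain with kernel $\pi_t$ has mean $(\nu a-\sigma a^2)t+o(t)$, variance
$2\sigma at+o(t)$, and fourth moment $o(t)$. The corresponding martingale
problem is well posed. By the diffusion approximation theorem
\cite[Corollary 7.4.2]{EK}, these chains converge to the diffusion
\eqref{sde2} with $\nu$ in place of $\nu_0+\nu_1w$. By the semigroup
property, $\pi_t$ is the transition kernel of this diffusion for dyadic $t$.
The same holds for all $t\in\mathbb D$, because
$\pi_t(a,\cdot)\to\delta_a$ locally uniformly as $t\to0$.

By \eqref{theta}, $\pi_1(a,\{0\})\geq1-Ca$. This is impossible if
$\sigma=0$, so $\sigma>0$.

\emph{Step 3: dependence on $w$.} Carry out Steps 1 and 2 simultaneously for
a countable set of $w$ containing the integers. Start from sets with
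$W(A_n)\to1$, and let $Y=W(\xi^{A_n}_{t\sqrt n})$. Let $N$ be the number of
arrows, other than loops, that leave infected sites before time $t\sqrt n$.
Put $S=\int_0^{t\sqrt n}|\xi^{A_n}_s|\,ds$ and $Z=N-\lambda S$. The
likelihood of the trajectory together with these arrows is proportional to
$\lambda^Ne^{-\lambda S}$. Hence
\[
 \partial_w\Var Y=\frac{\E[(Y-\E Y)^2Z]}{\lambda\sqrt n},\qquad
 \partial_w^2\,\E Y=\frac{\E[(Y-\E Y)(Z^2-N)]}{\lambda^2n}.
\]
By Lemma \ref{L.mart}(a) and Burkholder's inequality,
$\E N^2+\E Z^4\leq Ct^2n^2$ for large $n$. The bounds behind
\eqref{moments} hold uniformly for bounded $w$, so by Cauchy--Schwarz both
derivatives are $O(t^{3/2})$. Let $n\to\infty$, divide by $t$, and let
$t\to0$. We find that $\sigma$ does not depend on $w$, and that
$\nu=\nu_0+\nu_1w$ is affine in $w$. By Proposition \ref{P.crit}(b),
$\pi_1(1,\cdot)\to\delta_0$ as $w\to-\infty$, so $\nu_1>0$.

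The constants $\sigma,\nu_0,\nu_1$ are determined by the limits at dyadic
times and integer $w$. Fix a subsequence along which these limits exist. For
any other times and any other $w$, the argument above shows that all further
subsequential limits are given by \eqref{sde2}. So convergence holds along
the fixed subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
We may assume that $m_u$ converges to some $m>0$. Start the process from
$V$, and fix a small $s>0$. By \eqref{theta}, the variables
$|\xi^V_{s\sqrt n}|/\sqrt n$ are tight. By \eqref{step},
$W(\xi^V_{s\sqrt n})\geq c/s$ with probability at least $1-e^{-c/s^2}$. By
Proposition \ref{P.limit}, any subsequential limit of $W(\xi^V_{t\sqrt n})$
evolves after time $s$ according to \eqref{sde2}. The diffusion started from
$+\infty$ is the increasing limit of the diffusions started from
$a\uparrow\infty$, and it is continuous on $(0,\infty)$. Letting $s\to0$, we
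conclude that $W(\xi^V_{t\sqrt n})$ converges in finite-dimensional
distributions to the solution $X$ of \eqref{sde2} started from $+\infty$. By
Proposition \ref{P.memory}, applied at time $t\sqrt n-3u$, the same is true
of $|\xi^V_{t\sqrt n}|/\sqrt{mn}$.

It follows that $\limsup_n\PP\{\T\leq t\sqrt n\}\leq\PP\{X_t=0\}$.
Conversely, for $s,\eta\in(0,1)$, the Markov property and \eqref{theta} give
\[
 \limsup_n\PP\{\T>(t+s)\sqrt n\}\leq\PP\{X_t\geq\eta\}+C\eta/s .
\]
Letting $\eta\to0$ shows that $\T/\sqrt n$ converges in law to the absorption
time of $X$.

Finally, $X_{t/\sigma}$ solves \eqref{sde} with
$\mu=(\nu_0+\nu_1w)/\sigma$. The theorem follows with $\kappa_1=m^{-1/2}$,
$\kappa_2=1/\sigma$, $\kappa_3=\sigma/\nu_1$ and $w_0=-\nu_0/\nu_1$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and
critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.

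\bibitem{BW} D. J. Barsky and C. C. Wu. Critical exponents for the contact
process under the triangle condition. \emph{J. Stat. Phys.} 91, 1998.

\bibitem{BCHSS} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and
J. Spencer. Random subgraphs of finite graphs: I. The scaling window under
the triangle condition. \emph{Random Structures Algorithms} 27, 2005.

\bibitem{BHL} G. Brightwell, T. House and M. Luczak. Extinction times in the
subcritical stochastic SIS logistic epidemic. \emph{J. Math. Biol.} 77, 2018.

\bibitem{DM} V. Dewan and S. Muirhead. Upper bounds on the one-arm exponent
for dependent percolation models. \emph{Probab. Theory Related Fields} 185,
2023.

\bibitem{DL} R. G. Dolgoarshinnykh and S. P. Lalley. Critical scaling for
the SIS stochastic epidemic. \emph{J. Appl. Probab.} 43, 2006.

\bibitem{EK} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes:
Characterization and Convergence}. Wiley, 1986.

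\bibitem{Foxall} E. Foxall. Extinction time of the logistic process.
\emph{J. Appl. Probab.} 58, 2021.

\bibitem{Hutchcroft} T. Hutchcroft. Percolation on hyperbolic graphs.
\emph{Geom. Funct. Anal.} 29, 2019.

\bibitem{HW} M. Hutzenthaler and A. Wakolbinger. Ergodic behavior of locally
regulated branching populations. \emph{Ann. Appl. Probab.} 17, 2007.

\bibitem{LS} S. Lalley and W. Su. Contact processes on random regular
graphs. \emph{Ann. Appl. Probab.} 27, 2017.

\bibitem{Lambert} A. Lambert. The branching process with logistic growth.
\emph{Ann. Appl. Probab.} 15, 2005.

\bibitem{Liggett} T. M. Liggett. \emph{Stochastic Interacting Systems:
Contact, Voter and Exclusion Processes}. Springer, 1999.

\bibitem{MV} J.-C. Mourrat and D. Valesin. Phase transition of the contact
process on random regular graphs. \emph{Electron. J. Probab.} 21, 2016.

\bibitem{Nachmias} A. Nachmias. Mean-field conditions for percolation on
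finite graphs. \emph{Geom. Funct. Anal.} 19, 2009.

\bibitem{Newman} C. M. Newman. Normal fluctuations and the FKG inequalities.
\emph{Comm. Math. Phys.} 74, 1980.

\bibitem{OpenAI} OpenAI. Nonuniqueness of percolation on nonamenable
quasi-transitive graphs. Preprint, github.com/openai/math, September 2026.

\bibitem{Sakai} A. Sakai. Mean-field critical behavior for the contact
process. \emph{J. Stat. Phys.} 104, 2001.

\bibitem{Sch98} R. H. Schonmann. The triangle condition for contact
processes on homogeneous trees. \emph{J. Stat. Phys.} 90, 1998.

\bibitem{Sch01} R. H. Schonmann. Multiplicity of phase transitions and
mean-field criticality on highly non-amenable graphs. \emph{Comm. Math.
Phys.} 219, 2001.

\bibitem{Swart} J. M. Swart. The contact process seen from a typical
infected site. \emph{J. Theoret. Probab.} 22, 2009.

\end{thebibliography}
\end{document}
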